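\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\Z{{\mathbb Z}}\def\G{{\bf G}}
\def\a{{\mathfrak a}}\def\b{{\mathfrak b}}\def\ch{{\mathfrak c}}
\def\h{{\mathfrak h}}\def\n{{\mathfrak n}}\def\cl{{\mathfrak o}}
\def\CE{{\cal E}}\def\CH{{\cal H}}\def\CM{{\cal M}}\def\CO{{\cal O}}
\def\ga{\gamma}\def\Ga{\Gamma}\def\la{\lambda}\def\La{\Lambda}\def\ph{\varphi}
\def\tr{\operatorname{tr}}\def\Re{\operatorname{Re}}\def\fin{{\rm fin}}
\def\sp#1{\langle #1\rangle}
\def\prf{\noindent{\bf Proof: }}
\def\qed{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Selberg zeta functions of non-compact arithmetic quotients}
\author{Claude}
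\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Fried showed that the analytic torsion of a compact real hyperbolic manifold, and the holomorphic torsion of a compact complex hyperbolic one, are special values of zeta functions built from closed geodesics \cite{F86,F88}. This was carried to higher rank by Moscovici and Stanton \cite{MS91,MS18}, Deitmar \cite{D11} and Shen \cite{Sh}. Before one can speak of a special value, the zeta function has to be continued beyond its half plane of convergence. In \cite{D11} this is done for the maximal cuspidal parabolic subgroups of all semisimple groups, by means of the Lefschetz formula of \cite{D07}.

These papers assume the lattice to be uniform. Many of the lattices which matter most in number theory and Arakelov theory are not, for instance ${\rm SL}_n(\Z)$, ${\rm Sp}_{2g}(\Z)$ and the indefinite integral orthogonal groups in five or more variables. In the presence of cusps the continuation is known in real rank one \cite{GW,GP} and for Hilbert modular surfaces \cite{Gon}. For ${\rm SL}_3(\Z)$, Deitmar and Hoffmann \cite{DH} obtained enough information to deduce the asymptotics of class numbers of complex cubic orders. A Lefschetz formula for finite volume quotients is conjectured in \cite{D04}. We know of no irreducible lattice of $\Q$-rank at least two for which a continuation to the whole plane has been proved.

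In this paper we show that \emph{the logarithmic derivative of the generalized Selberg zeta function extends meromorphically to $\C$ for every congruence group, of any real and rational rank} (Theorem \ref{main}). A more general form, Theorem \ref{adelic}, covers all reductive groups over $\Q$. It includes the zeta functions attached to holomorphic torsion, with cusp corrections in the weights of non-compact families of geodesics. Two things that are known in the compact case are not proved here. We do not show that the poles are simple with integral residues, so the zeta function itself is only continued along paths avoiding a discrete set. Nor do we identify a special value with a regularized torsion.

The difficulty is that Arthur's trace formula contains weighted characters and weighted orbital integrals whose Fourier transforms are unknown in general. We avoid computing them. Geodesics of length $t$ are detected by a multiplier supported at the Weyl conjugates of a point $tH$ in a Cartan subalgebra. The ray $tH$ usually lies in walls along which the trace formula fails to be invariant, so we use a parallel ray $X+tH$ instead. On the orbital integrals this costs only a constant factor. But off the walls every integral of a weighted character is a finite sum of residues, and these residues are \emph{invariant} distributions. It follows that only zero- and one-dimensional families of representations survive. On the geometric side, what remains of the parabolic terms are zeta functions of the same kind for Levi subgroups, which allows an induction.

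The unipotent terms are removed by multiplying the test function by a virtual character. This device is due to Deitmar and Hoffmann \cite{DH}, who use it to remove all parabolic terms. In general a character which does that has zeros on the Cartan subgroup in question and cannot be divided out afterwards, whereas ours can. The link between residues of weighted characters and invariant distributions goes back to Arthur \cite{A89a}, and the treatment of the geometric side is modelled on his work on cuspidal functions \cite{A89b,A93}.

\section{Notation}

Let $\G$ be a connected reductive group over $\Q$. For the trace formula we follow the notation of \cite{A05}. We fix a minimal Levi subgroup and a good maximal compact subgroup of $\G(\A)$, with real component $K$. A \emph{rational Levi subgroup} $L$ is understood to contain the minimal one. It comes with a map $H_L:L(\A)\to\a_L$, whose kernel in $L(\R)$ we denote by $L^1$. We put $G=\G^1$ and discard the split centre of $\G$, so that $\a_\G=0$. Whatever is said about $G$ also applies to the groups $L^1$. A \emph{real Levi subgroup} $R$ of $G$ has a decomposition $R=M_RA_R$, and $\dim A_R$ is its \emph{split rank}.

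Let $\h$ be the real form of a complex Cartan subalgebra on which the roots are real. We take it to contain a maximal split subspace, and thus all $\a_L$ and $\a_R$. Let $W$ be the complex Weyl group. An invariant inner product identifies $\h$ with its dual. Infinitesimal characters are points $\La$ of $\h_\C$ modulo $W$. The centre of the enveloping algebra is identified with the $W$-invariant polynomials $z$, in such a way that $\pi(zf)=z(\La_\pi)\pi(f)$.

Let $\CH(G)$ be the space of smooth, compactly supported, $K$-finite functions. We say that $f$ has \emph{radius} $r$ if its support moves the base point of $G/K$ by at most $r$. A \emph{Paley--Wiener function of type $r$} is the Fourier--Laplace transform $\hat\ph(\eta)=\int\ph(y)e^{\sp{\eta,y}}dy$ of a smooth function supported in $|y|\le r$.

Orbital integrals $\CO_\ga(f)$ are normalized by the square root of the Weyl discriminant. The constant term $f_R$ is regarded only through its orbital integrals. If the centralizer of $\ga$ lies in $R$, then $\CO_\ga(f)=\CO_\ga^R(f_R)$. The function $f$ is \emph{cuspidal} if $f_R=0$ for all $R\ne G$. We call it \emph{almost cuspidal} if $f_R=0$ for all $R$ of split rank at least two. In that case, for $R$ of split rank one, $f_R$ is a finite sum $\sum h_j\otimes\ph_j$ with cuspidal $h_j\in\CH(M_R)$ and $\ph_j\in C_c^\infty(A_R)$.

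We use the following three results.

\emph{The trace Paley--Wiener theorem} \cite{CD,A93}. Consider the virtual representations induced from $\tau\otimes e^\nu$, where $\tau$ is an elliptic tempered virtual representation of some $M_R$ and $\nu\in i\a_R$. The traces of a function in $\CH(G)$ on these can be prescribed as any Weyl invariant family of Paley--Wiener functions of $\nu$ which is finitely supported in $\tau$. They determine the orbital integrals.

\emph{The multiplier theorem} \cite{A83}. For $f\in\CH(G)$ of radius $r$ and $Y\in\h$ there is $f_Y\in\CH(G)$, of radius $r+|Y|$ and with the same $K$-types, such that
$$
\pi(f_Y)=\sum_{w\in W}e^{\sp{w\La_\pi,Y}}\,\pi(f).
$$
It depends smoothly on $Y$, and $f\mapsto f_Y$ commutes with the left and right actions of $K$ and of the Lie algebra.

\emph{The trace formula.} Fix $f_\fin\in C_c^\infty(\G(\A_\fin))$, supported on elements which lie in compact subgroups. For $f\in\CH(G)$ we write $J_\cl(f)$ and $J_\chi(f)$ for Arthur's distributions evaluated at $f\otimes f_\fin$. Here $\cl$ runs through the classes of elements of $\G(\Q)$ with conjugate semisimple parts, and $\chi$ through the cuspidal data. Then
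\begin{equation}\label{TF}
\sum_\cl J_\cl(f)=\sum_\chi J_\chi(f).
\end{equation}
Both $\sum|J_\cl(f)|$ and $\sum|J_\chi(f)|$ are bounded by a constant times the $L^1$-norms of finitely many derivatives of $f$, see \cite{FL,FLM}.

Only \emph{integral} classes contribute to (\ref{TF}), that is, classes whose semisimple elements lie in compact subgroups of $\G(\A_\fin)$. If $\ga\in L(\Q)$ belongs to an integral class, then $\ga\in L^1$ by the product formula.

Finally, let $\CM$ be the space of continuous functions $j(t)=O(e^{Ct})$ on a half line $[t_0,\infty)$ whose Laplace transform $\int_{t_0}^\infty e^{-st}j(t)\,dt$ extends meromorphically to $\C$.

\section{The zeta function}

\subsection{The main theorem}\label{secmain}

In this subsection $\G$ is semisimple and simply connected, and none of its $\Q$-simple factors has a compact group of real points. Let $K_\Ga\subset\G(\A_\fin)$ be a compact open subgroup, let $\Ga=\G(\Q)\cap K_\Ga$, and let $\omega$ be a finite dimensional continuous representation of $K_\Ga$.

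Let $P=MAN$ be a parabolic subgroup of $G$ such that $\dim A=1$ and $M$ has a compact Cartan subgroup $B$. It need not be defined over $\Q$. Write $a_x=\exp(xH)$, where $H\in\a$ is the unit vector for which $a_x$ contracts $\n$ when $x>0$. Let $\CE_P(\Ga)$ be the set of conjugacy classes $[\ga]$ of $\Ga$ such that $\ga$ is conjugate in $G$ to an element $a_\ga b_\ga$ with $a_\ga=a_{l_\ga}$, $l_\ga>0$ and $b_\ga\in B$.

The centralizer $G_\ga$ is isomorphic to $A\times M_{b_\ga}$. We give it the product of $dx$ and the signed Euler--Poincar\'e measure, and let $v(\ga)$ be the volume of $\Ga_\ga\backslash G_\ga$. This volume is finite. Indeed, a non-trivial $\Q$-split torus in the centre of $\G_\ga$ would be conjugate to $A$, and its centralizer $L$ would satisfy $H_L(\ga)\ne0$, against the product formula.

\begin{theorem}\label{main}
For every finite dimensional representation $\tau$ of $M$ the series
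$$
L_{P,\tau,\omega}(s)=\sum_{[\ga]\in\CE_P(\Ga)}v(\ga)\,
\frac{\tr\omega(\ga)\,\tr\tau(b_\ga)}{\det(1-a_\ga b_\ga\,|\,\n)}\;e^{-sl_\ga}
$$
converges absolutely for $\Re(s)\gg0$ and extends to a meromorphic function on $\C$.
\end{theorem}

If $\Ga$ is neat, then $\ga$ and its powers have the same centralizer, and $L_{P,\tau,\omega}$ is the logarithmic derivative of
$$
Z_{P,\tau,\omega}(s)=\prod_{[\ga]\ {\rm primitive}}\ \prod_{N\ge0}
\det\big(1-e^{-sl_\ga}\ga\ \big|\ V_\omega\otimes V_\tau\otimes S^N(\n)\big)^{v(\ga)/l_\ga}.
$$
For uniform $\Ga$ this is the zeta function of \cite[Theorem 2.1]{D11}, where the exponent is written as an Euler characteristic.

\subsection{The adelic form}

For the induction we need a statement about all reductive $\G$. Let $R=MA$ be a real Levi subgroup of split rank one, $H\in\a$ a unit vector, $a_x=\exp(xH)$, and $h\in\CH(M)$ a cuspidal function.

Suppose that the hyperbolic part of $\ga\in G$ is conjugate to $a_{\pm x}$ with $x>0$. Then $\ga$ is conjugate to $a_{\pm x}b$, where $b\in M$ has trivial hyperbolic part and is unique up to conjugacy in $M$. We put $\CO_\ga^\pm(h)=\CO_b^M(h)$. For all other $\ga$ we put $\CO_\ga^\pm(h)=0$.

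For an integral class $\cl$ let $x_\cl$ be the length of the logarithm of its hyperbolic part. Choose a finite set of places $S=S_\cl$ large enough for Arthur's fine expansion (\ref{fine}) to hold for $\cl$, both in $\G$ and in its Levi subgroups. With the coefficients $a^\G(S,\ga)$ of that expansion we define
$$
c_\cl^\pm(h)=\sum_{\ga\in(\cl)_{\G,S}}a^\G(S,\ga)\,\CO_\ga(f_\fin)\,\CO_\ga^\pm(h),
$$
where $\CO_\ga(f_\fin)$ is taken over the finite places in $S$. Only finitely many classes meet a given compact subset of $\G(\A)$ up to conjugacy \cite[\S9]{A86}. So for each $T$ only finitely many $\cl$ with $x_\cl\le T$ have a non-zero coefficient.

\begin{theorem}\label{adelic}
For all $\G$, $f_\fin$, $R$, $H$, $h$ and every choice of the sets $S_\cl$, the series
$$
D_h(s)=\sum_\cl c_\cl^+(h)\,e^{-sx_\cl}
$$
converges absolutely for $\Re(s)\gg0$ and extends meromorphically to $\C$.
\end{theorem}

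\noindent{\bf Proof of Theorem \ref{main}: }
Let $f_\fin$ be $\tr\omega/{\rm vol}(K_\Ga)$ on $K_\Ga$ and zero elsewhere. Let $h$ be the Euler--Poincar\'e function of $\tau$. Its unnormalized orbital integral, for the Euler--Poincar\'e measure, is $\tr\tau(b)$ at $b\in B$. It vanishes on all classes not meeting $B$, including the non-semisimple ones \cite[Theorem 5.1]{A89b}.

For semisimple $\ga$ the number $a^\G(S,\ga)$ is the adelic volume of the centralizer \cite[Theorem 8.2]{A86}. Unfolding and strong approximation turn the sum over $\cl$ into a sum over the classes of $\Ga$. The discriminants contribute
$$
|\det(1-a_\ga b_\ga\,|\,\n\oplus\bar\n)|^{-1/2}=e^{-|\rho_P|l_\ga}\det(1-a_\ga b_\ga\,|\,\n)^{-1}.
$$
Hence $D_h(s)=L_{P,\tau,\omega}(s+|\rho_P|)$. For trivial $\tau$ and $\omega$ all terms belonging to one class $\cl$ have the same sign, which gives absolute convergence in general.
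\qed

Sections \ref{sectest} to \ref{secend} contain the proof of Theorem \ref{adelic}.

\section{The test functions}\label{sectest}

\subsection{Twisting}

\begin{lemma}\label{twist}
There is a linear combination $\Psi$ of characters of finite dimensional representations of $G$ which vanishes on every integral class with $x_\cl=0$ and satisfies
$$
\Psi(a_xb)=e^{\kappa x}\Big(1+\sum_je^{-\kappa_jx}\theta_j(b)\Big),\qquad b\in M.
$$
Here the sum is finite, $\kappa$ and the $\kappa_j$ are positive, and the $\theta_j$ are linear combinations of finite dimensional characters of $M$.
\end{lemma}

\prf Let $E$ be a faithful self-dual representation of $\G$ over $\Q$, and let $d>0$ be the total dimension of its positive $H$-eigenspaces. The top $H$-eigenspace of $F=\wedge^dE$ is a real line, on which $M$ acts by $\pm1$. On integral classes with $x_\cl=0$ the eigenvalues are roots of unity of bounded degree, so $\tr F$ takes only finitely many values $c_i$ there. Put $\Psi=\prod_i(\tr F-c_i)^2$.
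\qed

For $f\in\CH(G)$ and $Y\in\h$ we set
$$
f^Y=\Psi\cdot f_Y .
$$
Polynomials on $\h$ act as differential operators in $Y$, and
\begin{equation}\label{zY}
z(\partial_Y)f^Y=(zf)^Y\qquad\text{for $W$-invariant }z.
\end{equation}

Let $\mu$ run through the weights of the representations occurring in $\Psi$. If $\pi$ has infinitesimal character $\La$, then $\prod_\mu(z-z(\La+\mu))$, taken with multiplicities, annihilates $\pi\otimes F$ for each of these representations $F$, see \cite[Theorem 5.1]{Ko}. Also $\pi(\tr F\cdot f)$ is the partial trace over $F$ of $(\pi\otimes F)(f)$. So there is a number $N$, depending only on $\Psi$, such that
\begin{equation}\label{kostant}
\pi\big((z^Nf)^Y\big)=0\qquad\text{if $z$ vanishes at all points }\La+\mu .
\end{equation}

\begin{lemma}\label{support}
Let $f$ have radius $r$, let $Q=LN_Q$ be a rational parabolic subgroup, and let $k\in K$. The function
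$$
m\mapsto\int_{N_Q(\R)}f^Y(k^{-1}mnk)\,dn
$$
vanishes unless $H_L(m)$ is within distance $r$ of the projection of some $wY$ to $\a_L$.
\end{lemma}

\prf The factor $\Psi$ comes out of the integral, so we may omit it. Let $\phi_Y$ be the resulting function multiplied by $\delta_Q^{1/2}$, and let $\phi$ be the same function formed with $f$. Let $\pi$ be an irreducible representation of $L^1$ and $\la\in i\a_L$. Then $\pi_\la(\phi)$ is the value at $(k,k)$ of the kernel of $f$ in the representation induced from $\pi_\la$. Hence
$$
\pi_\la(\phi_Y)=\sum_we^{\sp{\La_\pi,wY}}e^{\sp{\la,wY}}\,\pi_\la(\phi).
$$
Now $\phi$ is supported in $|H_L|\le r$. Fourier inversion in $\la$ shows that, outside the stated set, the restriction of $\phi_Y$ to a fibre of $H_L$ is annihilated by every $\pi$.
\qed

\subsection{The shifted ray}

By the trace Paley--Wiener theorem, $h$ is a finite sum of cuspidal functions each of which detects elliptic representations of a single infinitesimal character. Until the last step of the proof we assume that $h$ is of this kind, with infinitesimal character $k\perp H$. Consider the line
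$$
\ell=k+\C H\subset\h_\C .
$$
Choose $0\ne\psi\in C_c^\infty(\R)$. There is $f_0\in\CH(G)$ whose constant term at $R$ is the sum of the Weyl conjugates of $h\otimes\psi$, and whose traces vanish on all elliptic families not belonging to $R$. Let $r$ be its radius. The function $f_0$ is almost cuspidal, and $zf_0$ has vanishing orbital integrals whenever $z$ vanishes on $\ell$.

Let $\b$ be the ideal of polynomials on $\h_\C$ generated by these $z$, and let $I$ be the ideal of $\ell$. The zero set of $\b$ is $W\ell$. By the Nullstellensatz there are a polynomial $p$ and a number $m$ such that
\begin{equation}\label{p}
p|_\ell\ne0,\qquad p|_{w\ell}=0\ \text{ if }w\ell\ne\ell,\qquad pI^m\subset\b .
\end{equation}

In Section \ref{secweighted} we specify a finite set of hyperplanes in $\h$, called \emph{walls}, which does not depend on $f_0$. A point is \emph{$r$-deep} if its distance from each wall exceeds $r$. Choose $X\perp H$ at distance more than $r$ from each wall that contains $H$. For $t\ge t_0$ the points $X+tH$ are then $r$-deep and lie in one chamber. Our test function is
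$$
f_t=p(\partial_Y)f_0^Y\big|_{Y=X+tH}.
$$

\begin{lemma}\label{basic}
{\rm(a)} There is $C$ such that for each $n$,
$$
\sum_\cl|\partial_t^nJ_\cl(f_t)|+\sum_\chi|\partial_t^nJ_\chi(f_t)|=O(e^{Ct}).
$$
{\rm(b)} There are polynomials $p_+\ne0$ and $p_-$ with the following property. Define $\psi_\pm$ by $\hat\psi_\pm=p_\pm\hat\psi$. If $t$ is large and the hyperbolic part of $\ga$ has length $x>0$, then
$$
\CO_\ga(f_t)=\Psi(\ga)\big(\CO_\ga^+(h)\,\psi_+(x-t)+\CO_\ga^-(h)\,\psi_-(t-x)\big).
$$
\end{lemma}

\prf On tempered representations containing one of finitely many $K$-types, the real part of the infinitesimal character is bounded. By the Plancherel formula, all derivatives of $(f_0)_Y$ have $L^2$-norm $O(e^{C|Y|})$. The volume of the support, and the derivatives of $\Psi$ on it, are also of exponential size. This gives (a).

The multiplier is $\sum_wp(w\La)e^{\sp{w\La,X+tH}}$. For $\La=k+\nu H$ only those $w$ contribute which preserve $\ell$. They fix $k$ and map $H$ to $\pm H$. So on $\ell$ the multiplier is $p_+(\nu)e^{\nu t}+p_-(\nu)e^{-\nu t}$, where $p_+$ is a non-zero multiple of $p|_\ell$. Its effect is to replace $\psi(x)$ by $\psi_+(x-t)+\psi_-(x+t)$. Descent to the centralizer of the hyperbolic part of $\ga$ gives (b).
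\qed

\section{Weighted characters}\label{secweighted}

\subsection{A residue formula}

The following is a form of the Jeffrey--Kirwan residue formula, see \cite{BV}. Let $V$ be a Euclidean space and $\Sigma\subset V\setminus\{0\}$ a finite spanning set. Let $\ch$ be a chamber for the hyperplanes spanned by subsets of $\Sigma$. Let $g=\Phi/\Pi$, where $\Phi$ is a Paley--Wiener function of type $r$ on $V_\C$, and $\Pi$ is a product of \emph{factors} $\sp{\eta,\sigma}-c$ with $\sigma\in\Sigma$. All factors considered are assumed to have no zero on the contour $\varepsilon+iV$. Put
$$
T(y)=\int_{\varepsilon+iV}g(\eta)e^{\sp{\eta,y}}\,d\eta,\qquad
y\in\ch,\quad{\rm dist}(y,\partial\ch)>r .
$$

\begin{lemma}\label{residue}
{\rm(a)} $T$ is an exponential polynomial. Let $\Pi_0$ be a product of factors vanishing at a point $\eta_0$, such that $\Pi_0g$ is holomorphic at $\eta_0$. Then the part of $T$ with exponent $\eta_0$ equals $\Delta\big(\Pi_0\,g\,e^{\sp{\cdot,y}}\big)(\eta_0)$, for a differential operator $\Delta$ depending only on $\Pi_0$, $\varepsilon$ and $\ch$.

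{\rm(b)} Suppose that $\Phi$ is a Paley--Wiener function of $(\zeta,\eta)$, and that the numbers $c$ are affine functions of $\zeta$ with real linear part. For imaginary $\zeta$ outside finitely many hyperplanes, $T$ is a finite sum
$$
\sum_jR_j(\zeta)\,y^{\beta_j}e^{\sp{\eta_j(\zeta),y}}.
$$
The $\eta_j$ are affine with real linear part, and each $R_j$ is a Paley--Wiener function divided by a polynomial.
\end{lemma}

\prf Suppose that the vectors $\sigma$ of some distinct factors $\Pi_i$ are linearly dependent. Then there is a relation $\sum d_i\Pi_i=d$ with $d$ independent of $\eta$ and $d_1\ne0$. If $d$ is not identically zero, multiply $1/\Pi$ by $\sum d_i\Pi_i/d$. Otherwise multiply it by $-\sum_{i>1}d_i\Pi_i/(d_1\Pi_1)$. Repeating this, we write $1/\Pi$ as a combination of fractions whose distinct factors have independent $\sigma$. The coefficients are rational in $\zeta$.

If the $\sigma$ in such a fraction do not span $V$, they lie in one of the hyperplanes. Integrating first in the direction normal to it gives zero, since $y$ is at distance more than $r$ from it.

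If they form a basis, write $\Phi$ as a superposition of exponentials $e^{\sp{\eta,y'}}$ with $|y'|\le r$. The integral becomes a product of integrals in one variable. Each of them is zero or a residue, according to the side of the contour on which the pole lies and the sign of a coordinate of $y+y'$. That sign is determined by $\ch$. So we obtain either zero or the iterated residue at the common zero of the factors. This proves (b), the first claim of (a), and the second claim when $\Pi=\Pi_0$.

In general we can write $g=\Phi_1/(\Pi_0\Pi_1)$ with $\Pi_1(\eta_0)\ne0$ and $\Phi_1$ of type $r$. Choose a polynomial $q$ such that $q\Pi_1$ equals $1$ to high order at $\eta_0$ and vanishes to high order at the other exponents of $T$. The operator $(q\Pi_1)(\partial_y)$ extracts the part of $T$ with exponent $\eta_0$. It replaces $g$ by $q\Phi_1/\Pi_0$, whose numerator agrees with $\Pi_0g$ to high order at $\eta_0$.
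\qed

\subsection{Invariance of the residues}

Let $L$ be a rational Levi subgroup and $Q\supset L$ a rational parabolic subgroup. Let $J_L^Q(\pi,f)$ be the weighted character of the constant term of $f$ along $Q$, formed with normalized intertwining operators at the real place. We need two kinds of \emph{families} $\pi_\la$. In both, $\la=\zeta+\eta$ runs through $U_\C\oplus V_\C$ for orthogonal subspaces $U$ and $V$ of $\h$.

\begin{itemize}
\item[(I)] $V=\a_{L_1}$ for a rational Levi subgroup $L_1\supset L$ with $\a_L=\a_{L_1}\oplus\a_Q$, and $U$ is the orthogonal complement of $V$ in $\a_L$. The family consists of the twists of an irreducible unitary representation of $L^1$ occurring in the spectral expansion.
\item[(II)] $Q=\G$, $V=\a_L$, and $U=\a_{R_1}$ for a real Levi subgroup $R_1$ of $L^1$. The family is induced from $\delta\otimes e^\la$, where $\delta$ is a constituent of an elliptic tempered virtual representation of $M_{R_1}$.
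\end{itemize}
There are countably many families. In either case the infinitesimal character is $\La_0+\la$ for some $\La_0$, and we put
$$
J(\la,f)=J_L^Q(\pi_\la,f),\qquad
u(\zeta,f)=\int_{iV}J(\zeta+\eta,f)\,d\eta\quad(\zeta\in iU).
$$

We recall three properties.

\begin{itemize}
\item[(W1)] For $f\in\CH(G)$ of radius $r$, the function $J(\la,f)$ is a Paley--Wiener function of type $r$ divided by a product of factors $\sp{\la,\alpha^\vee}-c$, where the $\alpha^\vee$ are restricted coroots. It is regular for imaginary $\la$. This holds because the normalized operators are rational on each $K$-type and unitary on the imaginary space \cite[I, Theorem 2.1]{A89a}.
\item[(W2)] $J(\la,\cdot)$ is a meromorphic family of distributions on $G$, and the real parts of the numbers $c$ lie in a discrete set independent of $f$. This follows from the continuation of the intertwining operators on smooth vectors \cite{VW}.
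\item[(W3)] $J(\la,\cdot)$ is invariant under conjugation by $K$. For $Z$ in the Lie algebra of $G$,
$$
J(\la,{\rm ad}(Z)f)=\sum_{L\subset Q'\subsetneq Q}J_L^{L'}(\pi_\la,f_{Q',Z}).
$$
Here $L'$ is the Levi component of $Q'$, and $f_{Q',Z}$ is an average over $k\in K$, with a weight, of the constant terms $\delta_{Q'}^{1/2}(m)\int f(k^{-1}mnk)\,dn$. This is the derivative of \cite[Lemma 8.3]{A81}, applied in the Levi component of $Q$.
\end{itemize}

We can now define the walls. For a given family let $\La^1,\dots,\La^d$ be the distinct affine maps among $\la\mapsto w(\La_0+\la+\mu)$. Since there are only countably many families, we can choose $\xi\in\h$ such that in each family the functions $\sp{\La^j(\la),\xi}$ are distinct.

For each proper rational Levi subgroup $L_1$ put $V=\a_{L_1}$. Let $\Sigma_V$ be a finite spanning subset of $V\setminus\{0\}$ containing the non-zero projections to $V$ of the restricted coroots and of the vectors $w\xi-w'\xi$. The \emph{walls} are the inverse images, under the maps $Y\mapsto{\rm pr}_V(wY)$, of the hyperplanes of $V$ spanned by subsets of $\Sigma_V$. If $Y$ is $r$-deep, then in particular $|{\rm pr}_V(wY)|>r$. So Lemma \ref{support} gives:
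\begin{equation}\label{vanish}
\parbox{0.83\textwidth}{If $f$ has radius $r$ and $Y$ is $r$-deep, then the constant terms of the $K$-conjugates of $f^Y$ along a rational parabolic subgroup $L'N'$ vanish on $\ker H_{L''}$, for every proper rational Levi subgroup $L''\supset L'$.}
\end{equation}

\begin{proposition}\label{key}
Fix a family and a chamber in $\h$. Let $f\in\CH(G)$ have radius $r$, and let $Y$ run through the $r$-deep points of the chamber.

{\rm(a)} For $\zeta\in iU$ outside finitely many hyperplanes, $u(\zeta,f^Y)$ is a finite sum
$$
\sum_jR_j(\zeta)\,Y^{\beta_j}e^{\sp{\La_j(\zeta),Y}}.
$$
Each $\La_j:U_\C\to\h_\C$ is affine and injective with real linear part, and each $R_j$ is a Paley--Wiener function divided by a polynomial.

{\rm(b)} If the orbital integrals of $f$ vanish, then $u(\zeta,f^Y)=0$ for all $\zeta\in iU$.
\end{proposition}

\prf Fix $\la$ and consider $\phi(Y)=J(\la,f^Y)$ on all of $\h$. By (\ref{zY}) and (\ref{kostant}), $\phi$ is annihilated by every polynomial vanishing to order $N'$ at the points $\La^j(\la)$, for some $N'$ independent of $\la$ and $f$. Hence $\phi$ is an exponential polynomial, and
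$$
\phi(Y)=(q_Y(\partial)\phi)(0)
$$
for any polynomial $q_Y$ which agrees with $e^{\sp{\cdot,Y}}$ to order $N'$ at these points.

For generic $\la$, Hermite interpolation in the single variable $\sp{\cdot,\xi}$ provides polynomials which equal $1$ to order $N'$ at one of the points and vanish to that order at the others. The denominators of their coefficients are products of the functions $\sp{\La^i(\la)-\La^j(\la),\xi}$. We use them to combine the Taylor polynomials of $e^{\sp{\cdot,Y}}$ into a choice of $q_Y$. For any polynomial $q$ we have $(q(\partial)\phi)(0)=J(\la,\Psi\cdot zf)$ with $z=\sum_wq\circ w$. Therefore
\begin{equation}\label{hermite}
J(\la,f^Y)=\sum_{j,\beta}g_{j,\beta}(\la,f)\,Y^\beta e^{\sp{\La^j(\la),Y}},
\end{equation}
where $g_{j,\beta}(\la,f)$ is a combination of terms $J(\la,\Psi\cdot zf)$ with rational coefficients independent of $f$.

Now move the contour $iV$ to $\varepsilon+iV$, with $\varepsilon$ small and generic. By (W2) this can be done independently of $f$. For $\La^j=w(\La_0+\la+\mu)$, the exponential in (\ref{hermite}) depends on $\eta$ through $e^{\sp{\eta,y}}$ with $y={\rm pr}_V(w^{-1}Y)$. By (W1) and the definition of the walls, Lemma \ref{residue} applies to each term. (If $V=0$ there is nothing to integrate.) The exponents it produces are $w(\La_0+\mu+\zeta+\eta_j(\zeta))$. They are injective in $\zeta$ because $U\perp V$. This proves (a).

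For (b), fix $\zeta$ outside the countably many hyperplanes which occur as the $K$-types vary. The coefficient of $Y^\beta e^{\sp{\La,Y}}$ in $u(\zeta,f^Y)$ is a linear form $\Theta_{\La,\beta}(f)$ on $\CH(G)$. We show that it is an invariant distribution which is finite under the centre of the enveloping algebra.

For given $\La$ only finitely many points $\eta_0$ contribute. By (W2), at each of them one denominator $\Pi_0$ serves for all $f$. So Lemma \ref{residue}(a) shows that $\Theta_{\La,\beta}$ extends to a distribution and vanishes for large $|\beta|$. By (\ref{zY}) it is then annihilated by a fixed power of $z-z(\La)$, for every $z$.

It is clearly invariant under $K$. Apply (W3) to $f^Y$, noting that ${\rm ad}(Z)(f^Y)=({\rm ad}(Z)f)^Y$. For $Q'\subsetneq Q$ we have $\dim\a_{L'}>\dim\a_Q=\dim\a_L-\dim V$. Hence $\a_{L'}\cap V$ is non-zero, and equals $\a_{L''}$ for a proper rational Levi subgroup $L''\supset L'$. Translating $\la$ by $\eta\in i\a_{L''}$ amounts to multiplying $(f^Y)_{Q',Z}$ by $e^{\sp{\eta,H_{L''}}}$. By Fourier inversion and (\ref{vanish}), the integral over $i\a_{L''}$ is zero. So $u(\zeta,({\rm ad}(Z)f)^Y)=0$ on an open set of $Y$, and every $\Theta_{\La,\beta}$ is invariant.

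By Harish-Chandra's regularity theorem \cite{HC}, $\Theta_{\La,\beta}$ is a locally integrable class function. It therefore annihilates functions with vanishing orbital integrals. This proves (b) for a dense set of $\zeta$, and by continuity for all.
\qed

\begin{corollary}\label{lines}
For every family and $t\ge t_0$ the following holds.
\begin{itemize}
\item If $\dim U\ge2$, then $u(\zeta,f_t)=0$.
\item If $\dim U=1$, then $u(\zeta,f_t)$ is a finite sum $\sum_jR_j(\zeta)\,t^{n_j}e^{(a_j\zeta+b_j)t}$, with real $a_j\ne0$ and $R_j$ as above.
\item If $U=0$, then $u(0,f_t)$ is an exponential polynomial in $t$.
\end{itemize}
\end{corollary}

\prf By (\ref{zY}) and Proposition \ref{key}(b), the ideal $\b$ annihilates $u(\zeta,f_0^Y)$ on the $r$-deep part of the chamber. By (\ref{p}), $I^m$ annihilates $p(\partial_Y)u(\zeta,f_0^Y)$. So all exponents of this function lie on $\ell$. For generic $\zeta$ distinct maps $\La_j$ take distinct values. Hence only those $\La_j$ survive which map $U_\C$ into $\ell$. Since they are injective, the claim follows.
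\qed

\section{The spectral side}

\begin{proposition}\label{spectral}
The function $t\mapsto\sum_\chi J_\chi(f_t)$ lies in $\CM$.
\end{proposition}

\prf We first treat a single $\chi$. By \cite[Theorem 8.2]{A82}, in the form given in \cite[\S4]{A88b}, $J_\chi$ is, on functions with given $K$-types, a finite sum of integrals over spaces $i\a_L$. The integrands come from $(\G,L)$-families attached to unitary representations of $L(\A)$. Each of these is a product of two $(\G,L)$-families. The first comprises the global normalizing factors and the normalized operators at the finite places. The second consists of the normalized operators at the real place.

The splitting formula \cite[\S7]{A88a} writes the integrand as a sum of products $c(\la)J_L^Q(\pi_\la,f)$. The sum runs over pairs $L_1$, $Q$ with $\a_L=\a_{L_1}\oplus\a_Q$, and $c$ is formed from the first family inside $L_1$. The normalizing factors in $L_1$ do not change when $\la$ is translated by $i\a_{L_1}$. Neither do the weighted characters at the finite places, since the constant terms of $f_\fin$ are supported in $\ker H_{L_1}$. So $J_\chi(f)$ is a finite sum of integrals
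\begin{equation}\label{cu}
\int_{iU}c(\zeta)\,u(\zeta,f)\,d\zeta
\end{equation}
for families of kind (I). The function $c$ is meromorphic on $U_\C$, regular on $iU$, and integrable against some negative power of $1+|\zeta|$, see \cite[\S8]{A82}.

Put $f=f_t$ and apply Corollary \ref{lines}. Only the case $\dim U=1$ needs an argument. We indent the contour at the finitely many poles of the $R_j$ and separate the terms. The Laplace transform becomes a sum of integrals
$$
\int c(\zeta)R_j(\zeta)\,\frac{e^{-(s-a_j\zeta-b_j)t_0}}{(s-a_j\zeta-b_j)^{n}}\,d\zeta .
$$
To continue such an integral to a given disc, move a compact piece of the contour far enough to one side. This adds finitely many residues, each meromorphic in $s$. So $j_\chi(t)=J_\chi(f_t)$ lies in $\CM$.

It remains to sum over $\chi$. Let $\chi$ be represented by a cuspidal representation of $L$, with infinitesimal character $\La_\chi\perp\a_L$. The level and the $K$-types are fixed, so only finitely many $\chi$ with bounded $\La_\chi$ contribute. From a fixed basis of $\a_L^\perp$ choose $e$ with $|\sp{\La_\chi,e}|\ge c|\La_\chi|$, and put
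$$
z_\chi(\La)=\prod_{w,\mu}\sp{w\La-\La_\chi-\mu,\,e}^N .
$$
By (\ref{zY}) and (\ref{kostant}), $z_\chi$ annihilates $J_\chi(f_0^Y)$. By (\ref{cu}) and the proof of Corollary \ref{lines}, $I^m$ annihilates $p(\partial_Y)J_\chi(f_0^Y)$ near our ray. Modulo $I$, the polynomial $z_\chi(\La)$ equals $z_\chi(k+\sp{\La,H}H)$. Hence
$$
q_\chi(\partial_t)\,j_\chi=0,\qquad q_\chi(\nu)=\big(z_\chi(k+\nu H)/z_\chi(k)\big)^m .
$$
For large $\La_\chi$ the denominator is non-zero, the degree of $q_\chi$ is at most a fixed number $d$, and $q_\chi\to1$ coefficientwise as $\La_\chi\to\infty$.

Write $q_\chi(\nu)=\sum_nq_{\chi,n}\nu^n$. Integration by parts gives
$$
\int_{t_0}^\infty e^{-st}j_\chi(t)\,dt=\frac{e^{-st_0}}{q_\chi(s)}\sum_{0\le i<n\le d}q_{\chi,n}\,s^{n-1-i}\,j_\chi^{(i)}(t_0).
$$
On a given disc, for all but finitely many $\chi$, the right hand side is holomorphic and bounded by a constant times $\sum_{i<d}|j_\chi^{(i)}(t_0)|$. By Lemma \ref{basic}(a) these bounds are summable, and for $\Re(s)\gg0$ the sum over $\chi$ commutes with the Laplace transform.
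\qed

\section{The geometric side}

\subsection{Almost cuspidal functions}

For rational Levi subgroups $L\subset L'$ let $I_L^{L'}(\ga,\cdot)$ be Arthur's invariant distribution at the real place. The weighted orbital integrals satisfy
\begin{equation}\label{JI}
J_L(\ga,f)=\sum_{L'\supset L}I_L^{L'}\big(\ga,\phi_{L'}(f)\big),\qquad\ga\in L^1,
\end{equation}
see \cite[\S2]{A88a}. Here $\phi_{L'}(f)$ is any function in $\CH(L'^1)$ whose trace on a tempered representation $\pi$ is $\int_{i\a_{L'}}J_{L'}(\pi_\eta,f)\,d\eta$. So its traces are the functions $u(\zeta,f)$ of kind (II).

We use the following properties of the invariant distributions. In them $R_1$ and $R'$ are real Levi subgroups of $L'^1$.

\begin{itemize}
\item[(I1)] \emph{Descent} \cite[\S8]{A88a}. If $R_1\subset L(\R)$ contains the centralizer of $\ga$ in $L(\R)\cap L'^1$, then
$$
I_L^{L'}(\ga,g)=\sum_{R'\supset R_1}d(R')\,I_{R_1}^{R'}(\ga,g_{R'}).
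$$
The constant $d(R')$ vanishes unless the orthogonal complement of $\a_L$ in $\a_{R_1}$ projects isomorphically onto $\a_{R'}$. The same holds with real Levi subgroups in place of $L$ and $L'$.
\item[(I2)] \emph{Cuspidal functions} \cite[Theorem 5.1]{A93}. If $g$ is cuspidal on $R'$ and $\ga\in R_1$ is regular, then $I_{R_1}^{R'}(\ga,g)$ vanishes unless $\ga$ is elliptic in $R_1$. In that case, on each fibre of $R'\to A_{R'}$, it equals $|D^{R'}(\ga)|^{1/2}\Theta(\ga)$ for a virtual character $\Theta$ of $R'$. Here $D^{R'}$ is the Weyl discriminant.
\item[(I3)] \emph{Singular elements} \cite[\S2]{A88a}. Near a semisimple element whose connected centralizer lies in $R_1$, the function $I_{R_1}^{R'}(\cdot,g)$ is an orbital integral on $R_1$. For arbitrary $\ga\in R_1$ it is the limit, as $a\to1$ through regular elements of $A_{R_1}$, of $I_{R_1}^{R'}(a\ga,g)$ plus a combination of the $I_{R_2}^{R'}(a\ga,g)$ with $R_2\supsetneq R_1$.
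\end{itemize}

\begin{lemma}\label{descent}
Let $g\in\CH(L'^1)$ be almost cuspidal, and let $\ga\in L^1$ have hyperbolic part $\exp(xH_1)$ with $x>0$ and $|H_1|=1$. Then $I_L^{L'}(\ga,g)=0$ unless the centralizer $M_1A_1$ of $H_1$ in $L^1$ has split rank one. In that case write $\ga=\exp(xH_1)b$. Then $I_L^{L'}(\ga,g)$ is a finite sum of terms
$$
e^{\kappa x}\,\ph(cx)\,\CO_b^{M_1}(h'').
$$
Each term comes from a summand $h'\otimes\ph$ of a constant term $g_{R'}$ of split rank one. The numbers $\kappa\in\C$ and $c\in\R\setminus\{0\}$ and the cuspidal function $h''\in\CH(M_1)$ depend only on $H_1$, $R'$ and $h'$.
\end{lemma}

\prf Apply (I1) with $R_1$ the centralizer of $H_1$ in $L(\R)\cap L'^1$. The groups $R'$ which occur have split rank $\dim A_1$. This proves the first claim. If $\dim A_1=1$, then $\exp(xH_1)$ projects to the point $cx$ of $A_{R'}\cong\R$, with $c\ne0$. So a summand $h'\otimes\ph$ contributes $d(R')\ph(cx)F(\ga)$, where $F$ is the invariant distribution of $h'$ on $M_{R'}$, regarded as an $A_{R'}$-invariant function on $R_1$.

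Choose an open Weyl chamber $A^+$ of $A_{R_1}$ relative to $R'$ whose closure contains the ray $\exp(\R_+H_1)$. Let $a\in A^+$, and let $b\in M_1$ be regular. By (I2), $F(ab)=0$ unless $b$ is elliptic. For elliptic $b$ we use the formula of Hecht and Schmid \cite[Theorem 3.6]{HS}. It expresses $|D^{R'}/D^{R_1}|^{1/2}\Theta$ at $ab$ through the characters of $\n$-homology modules, that is, as a finite sum $\sum_ia^{\kappa_i}\Theta_i(b)$ with virtual characters $\Theta_i$ of $M_1$. On the elliptic set, $|D^{M_1}|^{1/2}\Theta_i$ is the orbital integral of a cuspidal function $h''_i$, a combination of pseudo-coefficients \cite{A93}. Hence
\begin{equation}\label{Fab}
F(ab)=\sum_ia^{\kappa_i}\,\CO_b^{M_1}(h_i'').
\end{equation}

Now let $b$ be any element of $M_1$ with trivial hyperbolic part. The centralizer in $R'$ of the semisimple part of $ab$ lies in $R_1$. So by (I3) both sides of (\ref{Fab}) are locally orbital integrals. All orbital integrals are determined by the nearby regular ones \cite{Bou}, so (\ref{Fab}) holds for this $b$.

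Finally let $a$ tend to $\exp(xH_1)$ inside $A^+$. The terms with $R_2\supsetneq R_1$ in (I3) vanish by (I1), since $h'$ is cuspidal. So (\ref{Fab}) holds at $\ga$.
\qed

\subsection{The parabolic terms}

Since the $K$-types of $f_t$ are fixed, only finitely many families of kind (II) contribute to $\phi_{L'}(f_t)$. By Corollary \ref{lines}, each $\phi_{L'}(f_t)$ is almost cuspidal.

We are free to multiply $p$ by $q(\sp{\cdot,H})$ for a non-zero polynomial $q$. This preserves (\ref{p}) and replaces $f_t$ by $q(\partial_t)f_t$. Choose $q$ to vanish to high order at $a_j\zeta_0+b_j$, for every pole $\zeta_0$ of every $R_j$ belonging to these finitely many families. Then all these $R_j$ become Paley--Wiener functions. By Fourier inversion in $\zeta$, each constant term of split rank one of $\phi_{L'}(f_t)$ is now a finite sum of functions
\begin{equation}\label{shape}
h'\otimes t^ne^{bt}\psi'(\,\cdot-at),\qquad a\in\R\setminus\{0\},\quad\psi'\in C_c^\infty(\R),
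\end{equation}
with data independent of $t$.

\begin{proposition}\label{geometric}
For large $t$ and every integral class $\cl$,
$$
J_\cl(f_t)=\Psi(\cl)\big(c_\cl^+(h)\,\psi_+(x_\cl-t)+c_\cl^-(h)\,\psi_-(t-x_\cl)\big)+E_\cl(t).
$$
Here $E_\cl(t)$ is a finite sum, over data independent of $\cl$ and $t$, of expressions
\begin{equation}\label{levi}
\sum_{\cl'\subset\cl}c_{\cl'}^+(h'')\;e^{\kappa x_{\cl'}}\,t^ne^{bt}\,\psi'(cx_{\cl'}-at),\qquad a,c\in\R\setminus\{0\}.
\end{equation}
The $\cl'$ are classes of a proper rational Levi subgroup $L$. The $c_{\cl'}^+(h'')$ are the coefficients of Theorem \ref{adelic} for $L$, the constant term $f_{\fin,L}$, the sets $S_{\cl'}=S_\cl$, and a cuspidal function $h''$.
\end{proposition}

\prf The fine expansion \cite[Theorem 8.1]{A86} reads
\begin{equation}\label{fine}
J_\cl(f)=\sum_L\frac{|W_0^L|}{|W_0^\G|}\sum_{\ga\in(L(\Q)\cap\cl)_{L,S}}a^L(S,\ga)\,J_L(\ga,f\otimes f_\fin),
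\end{equation}
where $W_0^L$ is the rational Weyl group. The splitting formula \cite[\S18]{A05} writes $J_L(\ga,f_t\otimes f_\fin)$ as a sum of products. The real factor of each is a weighted orbital integral at $\ga\in L^1$ of the constant term of $f_t$ along a parabolic subgroup. By (\ref{vanish}) it is zero unless that subgroup is $\G$. Thus
$$
J_L(\ga,f_t\otimes f_\fin)=J_L(\ga,f_t)\,\CO_\ga^L(f_{\fin,L}).
$$
The function $f_{\fin,L}$ is again supported on elements of compact subgroups.

The distribution $J_L(\ga,\cdot)$ is a measure, carried by elements whose semisimple part is conjugate to that of $\ga$, see \cite[\S18]{A05}. So the factor $\Psi$ makes it vanish on $f_t$ when $x_\cl=0$.

Let $x_\cl>0$. The term $L=\G$ is given by Lemma \ref{basic}(b). For $L\ne\G$ insert (\ref{JI}), and apply Lemma \ref{descent} to the functions (\ref{shape}). Up to conjugacy in $L^1$ there are only finitely many $H_1$ whose centralizer has split rank one. Summing over $\ga$ gives (\ref{levi}).
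\qed

\section{Meromorphic continuation}\label{secend}

\noindent{\bf Proof of Theorem \ref{adelic}: }
We argue by induction on $\dim\G$, so the theorem is known for the proper Levi subgroups.

Consider a term (\ref{levi}). If $c/a<0$, it vanishes for large $t$. If $c/a>0$, then for all but finitely many contributing $\cl'$ the Laplace transform of its summand is
$$
c_{\cl'}^+(h'')\,(-\partial_s)^n\Big[\,|a|^{-1}\,\hat\psi'\Big(\frac{s-b}a\Big)\,e^{-\left(\frac ca(s-b)-\kappa\right)x_{\cl'}}\Big].
$$
The other summands have entire Laplace transforms. By the induction hypothesis, $\sum_\cl|E_\cl(t)|=O(e^{Ct})$ and $\sum_\cl E_\cl\in\CM$.

We combine this with the trace formula (\ref{TF}), Lemma \ref{basic}(a) and Propositions \ref{spectral} and \ref{geometric}, and take Laplace transforms. It follows that
$$
\sum_\cl\Psi(\cl)\big(\hat\psi_+(s)\,c_\cl^+(h)+\hat\psi_-(-s)\,c_\cl^-(h)\big)e^{-sx_\cl}
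$$
converges absolutely for $\Re(s)\gg0$ and extends meromorphically to $\C$.

We apply the same argument to $\psi(\cdot-1)$, having chosen $X$ and $p$ to suit both functions. This multiplies $\hat\psi_+(s)$ by $e^s$ and $\hat\psi_-(-s)$ by $e^{-s}$, so we can eliminate $c_\cl^-(h)$. As $(e^{2s}-1)\hat\psi_+(s)$ is a non-zero entire function, the series
$$
D_h^\Psi(s)=\sum_\cl\Psi(\cl)\,c_\cl^+(h)\,e^{-sx_\cl}
$$
converges absolutely in a half plane and is meromorphic on $\C$. By linearity this holds for every cuspidal $h\in\CH(M)$.

It remains to remove $\Psi$. If $c_\cl^+(h)\ne0$, the semisimple elements of $\cl$ are conjugate to $a_xb$, with $x=x_\cl$ and $b$ in a maximal compact subgroup of $M$. By Lemma \ref{twist} we have $|\Psi(\cl)|\ge1$ for large $x_\cl$. So $D_h(s)$ converges absolutely in some half plane $\Re(s)>C$.

Let $T>0$. Expanding $1/\Psi$ in a geometric series gives
$$
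1=\Psi(a_xb)\sum_ie^{-\rho_ix}\vartheta_i(b)+O(e^{-Tx}),
$$
uniformly in such $b$. The sum is finite, and the $\vartheta_i$ are linear combinations of finite dimensional characters of $M$. The functions $\vartheta_ih$ are cuspidal, and $c_\cl^+(\vartheta_ih)=\vartheta_i(b)\,c_\cl^+(h)$. Hence
$$
D_h(s)-\sum_iD_{\vartheta_ih}^\Psi(s+\rho_i)
$$
is holomorphic in $\Re(s)>C-T$. Since $T$ is arbitrary, the theorem follows.
\qed

\section{Examples}

\subsection{Class numbers}

Let $O$ run through the isomorphism classes of orders in complex cubic fields. Let $R(O)$ be the regulator, and let $h(O)$ be the number of homothety classes of lattices whose ring of multipliers is $O$.

\begin{corollary}
The series
$$
\sum_O\frac{h(O)R(O)}{e^{sR(O)}-1},
$$
which is the logarithmic derivative of $\prod_O(1-e^{-sR(O)})^{h(O)}$, extends meromorphically to $\C$.
\end{corollary}

\prf Take $\Ga={\rm SL}_3(\Z)$ and $\omega=1$. Choose $P$ such that the elements of $\CE_P(\Ga)$ have eigenvalues $\varepsilon>1$ and $\varepsilon^{-1/2}e^{\pm i\theta}$. None of these is $\pm1$, so the characteristic polynomial is irreducible, and $\varepsilon$ is a unit in a complex cubic field.

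Regard $\Z^3$ as a lattice in this field, with ring of multipliers $O$. Then $\Ga_\ga$ is generated by the fundamental unit of $O$, and the primitive classes correspond bijectively to the homothety classes of lattices. Up to a common constant factor, $l_\ga=\log\varepsilon$ and $v(\ga)=R(O)$.

Finally, $\det(1-a_\ga b_\ga\,|\,\n)=\sum_j(-1)^je^{-j\alpha l_\ga}\tr(b_\ga\,|\wedge^j\n)$ for some $\alpha>0$. So, after rescaling, our series is $\sum_j(-1)^jL_{P,\wedge^j\n,1}(s+j\alpha)$, and Theorem \ref{main} applies.
\qed

\subsection{The holomorphic torsion zeta function}

Let $\G$ and $\Ga$ be as in Section \ref{secmain}, with $\Ga$ neat and $G/K$ Hermitian. In \cite[\S4.5]{D11} the holomorphic torsion of a compact quotient is expressed through functions $Z_{P,\tau,\omega}^0$. They arise from the Lefschetz formula when the Euler--Poincar\'e function is replaced by another cuspidal function $h_\tau$ on $M$. This function computes a de Rham index on one factor of $M$ and a Dolbeault index on the other.

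For arbitrary $\Ga$, Theorem \ref{adelic} continues $D_{h_\tau}(s-|\rho_P|)$ meromorphically to $\C$. Suppose that the family of closed geodesics in the class of $\ga$ is compact. Then $\G_\ga$ is anisotropic, so the class $\cl$ of $\ga$ consists of semisimple elements. Its coefficient is therefore the same product of a volume and an orbital integral as in the logarithmic derivative of $Z_{P,\tau,\omega}^0$ for uniform lattices. If the family is not compact, the coefficient contains in addition the unipotent terms of $\G_\ga$. This applies, for example, to the Siegel modular varieties of every genus and every level at least three.

\end{document}
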